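\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{step*}{Step}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ve{\varepsilon}
\def\ze{\zeta}
\def\ka{\kappa}
\def\la{\lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\ol{\overline}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\dist}{\operatorname{dist}}
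\newcommand{\PL}{\mathrm{PL}}
\newcommand{\PLloc}{\mathrm{PL}_{\mathrm{loc}}}
\newcommand{\SPL}{\mathrm{SPL}}

\title[Phragm\'en--Lindel\"of conditions in all dimensions]
{Phragm\'en--Lindel\"of conditions and ultradifferentiable solvability in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Surjectivity of a constant coefficient differential operator on real analytic functions or on a Roumieu class, and the existence of a continuous linear right inverse on smooth functions or on a Beurling class, are known to be equivalent to Phragm\'en--Lindel\"of conditions on algebraic varieties. General geometric descriptions of these conditions were available only in low dimensions. We give one in every dimension and codimension: each condition holds if and only if the real points are Zariski dense in all limits of the variety under real translations and dilations in a specified range. For operators on $\R^n$ the criterion is algebraic, and it is decidable in the smooth, analytic, and rational Gevrey cases. The Beurling classes on which an operator has a right inverse are determined by a single rational exponent.
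\end{abstract}

\maketitle

\section{Introduction}

A nonconstant polynomial $P$ in $n\ge 2$ variables defines the operator $P(D)$, $D=-i\partial$. It acts on $C^\infty(\R^n)$, on the space $\cA(\R^n)$ of real analytic functions, and on the non-quasianalytic classes $\cE^{(\om)}(\R^n)$ of Beurling type and $\cE^{\{\om\}}(\R^n)$ of Roumieu type, among which are the Gevrey classes. On $C^\infty(\R^n)$ and $\cE^{(\om)}(\R^n)$ it is always surjective; on the other two spaces it need not be. Our aim is to answer the following questions in terms of the geometry of $P$, for every $n$.
\begin{enumerate}[label=(Q\arabic*)]
\item When is $P(D)$ surjective on $\cA(\R^n)$, or on $\cE^{\{\om\}}(\R^n)$?
\item When does $P(D)$ have a continuous linear right inverse on $C^\infty(\R^n)$, or on $\cE^{(\om)}(\R^n)$?
\end{enumerate}
The first goes back to De Giorgi and Cattabriga \cite{DGC}, the second to L.~Schwartz.

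Our starting point is the treatment of the Borel map by Nenning, Rainer, and Schindl \cite{NRS}, which builds on \cite{BoMT}. They turn a range inclusion for Beurling classes into an estimate for entire functions by duality, and then evaluate this estimate with the Phragm\'en--Lindel\"of theorem in a half plane. For (Q1) and (Q2) the first half of this program was completed long ago, by H\"ormander \cite{Hor}, by Meise, Taylor, and Vogt \cite{MTV90,MTV96}, and by Braun, Meise, and Vogt \cite{BMV}. Each property is equivalent to the validity of a Phragm\'en--Lindel\"of theorem on the zero variety of $P$ or of its principal part $P_m$.

The second half is the problem of deciding on which varieties such theorems hold. Braun, Meise, and Taylor solved it for H\"ormander's local condition in the case of curves and of surfaces in $\C^3$ \cite{BMT04,BMT11}, which answers (Q1) for $\cA(\R^4)$. They also solved it for several global conditions on surfaces \cite{BMT05,BMT06a,BMT06b}, which answers (Q2) for $n=3$. In higher dimensions there are necessary conditions and results for special classes of varieties, see e.g.\ \cite{MTV98,BMT04,Hei}, but to our knowledge no characterization.

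We prove that one criterion works in all dimensions and for all these conditions. Consider the limits $T$ of the rescaled varieties
\[
(V-x_j)/r_j,\qquad x_j\in\R^n,\ r_j>0.
\]
Theorem \ref{thm:main} states that a pure dimensional variety $V$ satisfies any one of the conditions if and only if
\[
T\cap\R^n \text{ is Zariski dense in } T
\]
for every limit $T$ in a range of centers and scales attached to that condition. The theorem covers analytic germs of any codimension. For these, the local condition also governs the existence of extension operators for real analytic functions \cite{Vogt}.

For operators the result reads as follows. Call a nonzero polynomial \emph{of real type} if each of its irreducible factors is a constant multiple of a real polynomial that changes sign on $\R^n$. Let $P_{x,r}$ be the polynomial $z\mapsto P(x+rz)$ divided by its norm. Then, by Theorem \ref{thm:pde}:
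\begin{enumerate}[label=(\arabic*)]
\item $P(D)$ is surjective on $\cA(\R^n)$ if and only if all limits of $(P_m)_{x_j,r_j}$ with $|x_j|=1$ and $r_j\to0$ are of real type.
\item $P(D)$ has a continuous linear right inverse on $C^\infty(\R^n)$ if and only if all limits of $P_{x_j,r_j}$ with $r_j\to\infty$ are of real type.
\item The same holds for $\cE^{(\om)}(\R^n)$ with the range $r_j/\om(|x_j|)\to\infty$.
\item Surjectivity on $\cE^{\{\om\}}(\R^n)$ is characterized in the same way by iterated limits, in which first $|x|\to\infty$ and then $r/\om(|x|)\to0$.
\end{enumerate}
It follows that the properties in (1) and (2) are semialgebraic in the coefficients of $P$ and can be decided by an algorithm. It also follows that there is a rational number $\be(P)$ such that a right inverse on $\cE^{(\om)}(\R^n)$ exists precisely when $t^{\be(P)}=O(\om(t))$. The necessity of the criterion is close to known results. The new part is its sufficiency.

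The paper is organized as follows. Section \ref{sec:prelim} contains the definitions and the duality theorems that we quote. Section \ref{sec:cones} is the core: it shows that any failure of a Phragm\'en--Lindel\"of estimate is visible in a limit variety. The characterization is deduced in Section \ref{sec:char} and applied to operators in Section \ref{sec:pde}. In Section \ref{sec:comparison} we compare it with the results for surfaces and give examples.

\section{Classes, varieties, and Phragm\'en--Lindel\"of conditions}\label{sec:prelim}

We write $B(z,r)$ for open Euclidean balls in complex space. A \emph{cone} is a set invariant under multiplication by complex numbers. Monotonicity is meant in the weak sense.

\subsection{Weights and classes}

A \emph{gauge} is a continuous increasing function $\om:[0,\infty)\to[1,\infty)$ such that, for some $K\ge1$,
\[
\om(2t)\le K\om(t),\quad t\ge0,\qquad\text{and}\qquad\int_1^\infty\frac{\om(t)}{t^2}\,dt<\infty .
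\]
Then $\om(t)=o(t)$ and $\om(s+t)\le K(\om(s)+\om(t))$. We put $\om(z):=\om(|z|)$ for $z\in\C^n$.

A gauge is a \emph{weight function} if $\log t=o(\om(t))$ and $\varphi:=\om\circ\exp$ is convex. Up to an additive constant, these are the non-quasianalytic weights of \cite{BMT90}. Let $\varphi^*(x):=\sup_{y\ge0}(xy-\varphi(y))$. The class $\cE^{(\om)}(\R^n)$ (resp.\ $\cE^{\{\om\}}(\R^n)$) consists of all $f\in C^\infty(\R^n)$ such that, for each compact set $X$,
\[
\sup_{x\in X,\ \al\in\N^n}|\partial^\al f(x)|\,e^{-\varphi^*(r|\al|)/r}<\infty
\]
for all (resp.\ some) $r>0$. It carries its natural locally convex topology. The weight $1+t^{1/s}$, $s>1$, gives the Gevrey classes of order $s$.

\subsection{Plurisubharmonic functions on varieties}

A \emph{variety} $V$ is an analytic subset of an open set in $\C^n$ of pure dimension $k$, where $1\le k<n$. We use standard facts on finite projections and branched coverings; see \cite{Chirka}. As in \cite{MTV98}, $\PSH(V)$ is the set of functions $u:V\to[-\infty,\infty)$ that are locally bounded above, are plurisubharmonic on the regular part $V_{\mathrm{reg}}$, and satisfy $u(z)=\limsup_{V_{\mathrm{reg}}\ni\ze\to z}u(\ze)$ at singular points.

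The next lemma is well known; cf.\ \cite[Section 4]{Hor}. It is clear off the branch locus and follows in general from the removable singularity theorem.

\begin{lemma}\label{lem:push}
Let $W\neq\emptyset$ be a variety of dimension $k$, let $G\subseteq\C^k$ be a domain, and let $\pi:W\to G$ be proper and holomorphic. If $0\le u\in\PSH(W)$, then $w\mapsto\max\{u(z):\pi z=w\}$ is plurisubharmonic on $G$.
\end{lemma}

\subsection{The conditions}

Let $\xi\in V\cap\R^n$. We say that $V$ satisfies $\PLloc(\xi)$ if there are $A>0$ and $r_1\ge r_2>0$, with $V$ defined in $B(\xi,r_1)$, such that every $u\in\PSH(V\cap B(\xi,r_1))$ with $u\le1$ everywhere and $u\le0$ at the real points obeys
\[
u(z)\le A|\Im z|,\qquad z\in V\cap B(\xi,r_2).
\]

Now let $V$ be algebraic in $\C^n$ and let $\om$ be a gauge. In the next three conditions $u$ ranges over $\PSH(V)$, the inequalities are meant for all $z\in V$, and the $o$- and $O$-terms may depend on $u$.
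\begin{itemize}
\item $\SPL$: There is $A>0$ such that
\[
u\le|z|+o(|z|),\quad u|_{V\cap\R^n}\le0\quad\Longrightarrow\quad u\le A|\Im z|.
\]
\item $\PL(\om)$: There is $A>0$ such that for each $\rho>0$ there is $M>0$ with
\[
u\le|\Im z|+O(\om(z)),\quad u\le\rho|\Im z|\quad\Longrightarrow\quad u\le A|\Im z|+M\om(z).
\]
\item $\PL\{\om\}$: There are $A,\ka>0$ such that for all $\rho,\eta>0$ there are $\de,M>0$ with
\[
u\le|\Im z|+\ka\om(z),\quad u\le\rho|\Im z|+\de\om(z)\quad\Longrightarrow\quad u\le A|\Im z|+\eta\om(z)+M.
\]
\end{itemize}

The following theorem is all that we use about differential operators. Here $V(P):=\{z\in\C^n:P(z)=0\}$, and \emph{right inverse} always means continuous linear right inverse.

\begin{theorem}\label{thm:known}
Let $P$ have degree $m\ge1$ and let $\om$ be a weight function.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textup{(\cite{Hor}; see also \cite{BMT04})} $P(D)$ is surjective on $\cA(\R^n)$ if and only if $V(P_m)$ satisfies $\PLloc(\xi)$ for all $\xi\in V(P_m)\cap\R^n$ with $|\xi|=1$.
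\item \textup{(\cite{MTV90})} $P(D)$ has a right inverse on $C^\infty(\R^n)$, or equivalently on $\cD'(\R^n)$, if and only if $V(P)$ satisfies $\PL(\log(e+t))$.
\item \textup{(\cite{MTV96})} $P(D)$ has a right inverse on $\cE^{(\om)}(\R^n)$ if and only if $V(P)$ satisfies $\PL(\om)$.
\item \textup{(\cite{BMV})} $P(D)$ is surjective on $\cE^{\{\om\}}(\R^n)$ if and only if $V(P)$ satisfies $\PL\{\om\}$.
\end{enumerate}
\end{theorem}

\subsection{Limit varieties}

For closed sets $T,T'\subseteq\C^n$ let $d_H(T,T')$ be the Hausdorff distance of $T\cup\{\infty\}$ and $T'\cup\{\infty\}$ in the chordal metric of the sphere $\C^n\cup\{\infty\}$. The closed sets then form a compact metric space. Meeting a given open set and missing a given compact set are open conditions, and $(T,s)\mapsto T/s$ is continuous for $s>0$. We put
\[
V_{x,r}:=(V-x)/r,\qquad x\in\R^n,\ r>0 .
\]
When working near a point $\xi$, we first intersect $V$ with a small closed ball about $\xi$; the limits below do not depend on this ball. We use the following families:
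\begin{itemize}
\item $\cL_\xi(V)$: all limits of $V_{x_j,r_j}$ with $x_j\to\xi$ and $r_j\to0$;
\item $\cL(V)$: all limits of $V_{x_j,r_j}$, without restriction;
\item $\cL_{(\om)}(V)$: all limits of $V_{x_j,r_j}$ with $r_j/\om(x_j)\to\infty$;
\item $\cL_{\{\om\}}(V)$: all limits of $T_j/s_j$ with $s_j\to0$ and $T_j\in\cT_\om(V)$, where $\cT_\om(V)$ is the set of limits of $V_{x_i,\om(x_i)}$ with $|x_i|\to\infty$.
\end{itemize}
A closed set $T$ has \emph{enough real points} if every polynomial that vanishes on $T\cap\R^n$ vanishes on $T$. Otherwise we call $T$ \emph{deficient}. The empty set is not deficient.

\section{Reduction to cones}\label{sec:cones}

This section is devoted to the following theorem. Its functions $e_j$ measure an error that is tolerated near the real points.

\begin{theorem}\label{thm:core}
Let $V$ be a variety, $x_j\in\R^n$, and $0<a_j<b_j$. Assume either that $V$ is algebraic, or that $x_j\to\xi\in V$ and $b_j\to0$. Let $u_j\in\PSH(V\cap B(x_j,b_j))$, and let $e_j:[0,\infty)\to[0,\infty)$ be continuous and increasing. Suppose that
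\begin{enumerate}[label=\textup{(\alph*)}]
\item $u_j\le b_j$;
\item $u_j(z)\le e_j(|z-x_j|)$ at the real points $z$, and $\int_{a_j}^\infty e_j(t)t^{-2}\,dt\le1$;
\item $a_j^{-1}\sup_{V\cap B(x_j,a_j)}u_j\to\infty$.
\end{enumerate}
Then, along a subsequence, there are $y_j\in\R^n$ and $h_j>0$ such that $V_{y_j,h_j}$ converges to a deficient set and one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $y_j=x_j$ and $a_j\le h_j=o(b_j)$;
\item $y_j=\Re z_j$ and $h_j=|\Im z_j|$ for points $z_j\in V$ with $|z_j-x_j|=o(b_j)$ and $u_j(z_j)>e_j(|z_j-x_j|)$.
\end{enumerate}
\end{theorem}

\subsection{Auxiliary results}

Let $\Sigma_j\subseteq(0,\infty)$ be finite sets. A sequence of positive numbers $r_j$ \emph{avoids} $(\Sigma_j)$ if $\inf_{\sigma\in\Sigma_j}|\log(r_j/\sigma)|\to\infty$. The first lemma says that a variety, seen from a moving center, is asymptotically contained in one fixed cone except near a bounded number of scales.

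\begin{lemma}\label{lem:cone}
Let $0\le k\le n$, and let $Z\subseteq\C^n$ have dimension at most $k$. Assume either that $Z$ is algebraic and $x_j\in\C^n$ is arbitrary, or that $Z$ is a germ of an analytic set at $\xi$ and $x_j\to\xi$. After passing to a subsequence, there are an algebraic cone $C$ of pure dimension $k$ and sets $\Sigma_j\subseteq(0,\infty)$ of bounded cardinality with the following property.

Suppose that, along a further subsequence, $z_j\in Z\setminus\{x_j\}$, that $r_j:=|z_j-x_j|$ avoids $(\Sigma_j)$, and that $(z_j-x_j)/r_j\to\ze$. In the case of a germ suppose also that $r_j\to0$. Then $\ze\in C$.
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=k$ take $C=\C^n$. Let $n>k$. Choose $F\not\equiv0$ vanishing on $Z$: a polynomial of degree $N\ge1$ in the first case, and a holomorphic germ of order $N\ge1$ at $\xi$ in the second. Write
\begin{equation}\label{eq:taylor}
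F(x_j+z)=\sum_{l=0}^N c_{j,l}Q_{j,l}(z)+O(|z|^{N+1}),
\end{equation}
where $c_{j,l}\ge0$ and $Q_{j,l}$ is homogeneous of degree $l$ and of norm $1$. The remainder is zero in the first case and uniform in $j$ in the second. In both cases $c_{j,N}$ is bounded away from $0$ for large $j$. Pass to a subsequence with $Q_{j,l}\to Q_l$ for all $l$, and put $Q:=Q_0\cdots Q_N$ and
\[
\Sigma_j':=\big\{(c_{j,l}/c_{j,l'})^{1/(l'-l)}: l<l',\ c_{j,l}c_{j,l'}\ne0\big\}.
\]

Let $z_j,r_j,\ze$ be as in the statement, with $r_j$ avoiding $(\Sigma'_j)$. Along a subsequence there is $l$ such that all the numbers $c_{j,l'}r_j^{l'}$ with $l'\neq l$ are $o(c_{j,l}r_j^l)$. The remainder is then $o(c_{j,l}r_j^l)$ as well. Dividing the equation $F(z_j)=0$ by $c_{j,l}r_j^l$ gives $Q_l(\ze)=0$. Hence $Q(\ze)=0$.

Fix $\theta$ with $Q(\theta)\ne0$, and let $\pi:\C^n\to\C^{n-1}$ be linear with kernel $\C\theta$. The polynomial $Q_N$ is a multiple of the principal part of $F$, resp.\ of its initial form at $\xi$. Since $Q_N(\theta)\neq0$, the map $\pi$ is finite on $Z$. So $\pi(Z)$ is an algebraic set, resp.\ an analytic germ, of dimension at most $k$. The induction hypothesis for $\pi(Z)$ and $\pi x_j$ yields $C''$ and $\Sigma''_j$. Put
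\[
\Sigma_j:=\Sigma_j'\cup\Sigma_j'',\qquad C:=V(Q)\cap\pi^{-1}(C'').
\]
Each irreducible component of $\pi^{-1}(C'')$ has dimension $k+1$ and contains $\theta$, so $C$ has pure dimension $k$. If $r_j$ avoids $(\Sigma_j)$, then $Q(\ze)=0$ and therefore $\pi\ze\ne0$. Thus $|\pi(z_j-x_j)|$ is comparable to $r_j$ and avoids $(\Sigma_j'')$. It follows that $\pi\ze\in C''$, and so $\ze\in C$.
\end{proof}

Next comes a version for annuli of the half plane estimate used in \cite{NRS}.

\begin{lemma}\label{lem:annulus}
Let $\psi$ be subharmonic near $\{\al\le|\la|\le\be\}$, where $0<\al<\be$. Let $M_0,M_1\ge0$, and let $g\ge0$ be continuous on $[\al,\be]$. Assume that $\psi\le M_0$ for $|\la|=\al$, that $\psi\le M_1$ for $|\la|=\be$, and that $\psi(\pm t)\le g(t)$ for $\al\le t\le\be$. Then, for non-real $\la$ in the annulus,
\[
\psi(\la)\le 2M_0\frac{\al}{|\la|}+2M_1\frac{|\la|}{\be}+\frac{|\la|^2}{|\Im\la|}\int_\al^\be\frac{g(t)}{t^2}\,dt .
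\]
\end{lemma}

\begin{proof}
We may assume $\Im\la>0$. The function $h(\ze):=\frac2\pi\arg\frac{1+\ze}{1-\ze}$ is positive and harmonic in the upper half of the unit disc. It equals $1$ on the open semicircle, and $h(\ze)\le\frac4\pi\arctan|\ze|\le2|\ze|$. The maximum principle, with the four corners as exceptional points, gives
\[
\psi(\la)\le M_0h(-\al/\la)+M_1h(\la/\be)+\frac{\Im\la}{\pi}\int_{\al\le|t|\le\be}\frac{g(|t|)}{|t-\la|^2}\,dt.
\]
Now use $|t-\la|\ge|t|\Im\la/|\la|$.
\end{proof}

The last lemma is a qualitative relative of the Sibony--Wong inequality \cite{SW}. It follows from Kiselman's minimum principle \cite{Kis}: if $G$ is a ball and $\Psi(z,\tau)$ is plurisubharmonic on $G\times\C$ and independent of $\Im\tau$, then $\inf_\tau\Psi(\cdot,\tau)$ is plurisubharmonic or identically $-\infty$.

\begin{lemma}\label{lem:liouville}
Let $Y\subseteq\C^n\setminus\{0\}$ be a connected, locally closed complex submanifold that is invariant under $\C^*$. Let $\phi\ge0$ be plurisubharmonic on $Y$ with $\phi\le1$ on $Y\cap B(0,1)$. If $\phi$ vanishes on $\C^*p$ for all $p$ in a non-pluripolar subset of $Y$, then $\phi<1$ on $Y$.
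\end{lemma}

\begin{proof}
The function $\Psi(z,\tau):=\max_{\vartheta\in\R}\phi(e^{\tau+i\vartheta}z)$ is plurisubharmonic on $Y\times\C$ and independent of $\Im\tau$. Let $\eta>0$. The function $\inf_{t\in\R}(\Psi(z,t)-\eta t)$ equals $-\infty$ on a non-pluripolar set, hence on all of $Y$ by the minimum principle. As $\Psi\ge0$, for each $z$ there are arbitrarily large $t$ with $\Psi(z,t)\le\eta t$. So all slopes of the convex function $t\mapsto\Psi(z,t)$ are at most $\eta$. Since $\eta$ is arbitrary, this function is decreasing. It is at most $1$ near $-\infty$, whence $\phi(z)\le\Psi(z,0)\le1$. Finally, $\phi$ vanishes somewhere, so $\phi<1$ by the maximum principle.
\end{proof}

\subsection{Scheme of proof}

The quotient $r^{-1}\sup_{V\cap B(x_j,r)}u_j$ grows by an unbounded factor as $r$ decreases from $b_j$ to $a_j$. Since the number of exceptional scales is bounded, unbounded growth also takes place on a range of scales where $V$ is close to a cone. We rescale where the quotient is nearly maximal on that range, and obtain a limit function $\phi$ on the cone. If no deficient limit occurs, $\phi$ vanishes on the complex lines through generic real points. Lemma \ref{lem:liouville} then contradicts the normalization.

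Combining estimates along such lines with a theorem of Sibony--Wong type is an idea from the work of Braun, Meise, and Taylor on radial estimates at a fixed center; see \cite{BMT03}. Here the center moves, and the lines are only available as long annuli. What makes the argument work is that Lemma \ref{lem:annulus} is applied once to the whole range, so that no error accumulates from scale to scale.

\subsection{Proof of Theorem \ref{thm:core}}

Assume that no subsequence has the asserted property. We may pass to subsequences freely, and we derive a contradiction in seven steps. Replacing $u_j$ by $\max(u_j,0)$, we assume $u_j\ge0$. Suprema and maxima over the empty set are $0$.

\begin{step*}[I]
Choice of a cone $C$ and of a projection $\pi$.
\end{step*}

Let $C$ be the cone given by Lemma \ref{lem:cone} for $V$ and $x_j$. Adding its complex conjugate, we assume that $C$ is invariant under conjugation. Let $C_0$ be the cone at infinity of $V$ in the algebraic case, and its tangent cone at $\xi$ in the local case. The linear maps $\pi:\C^n\to\C^k$ whose kernel meets $C\cup C_0$ only at $0$ form a nonempty Zariski open set. We fix one with real coefficients.

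Then $\pi|_C$ and $\pi|_V$ are finite branched coverings, after shrinking $V$ about $\xi$ in the local case. So there are $d\in\N$ and an algebraic (resp.\ analytic) set $\Delta$ of dimension at most $k-1$, over whose complement $\pi|_V$ is a locally biholomorphic covering with $d$ sheets. Apply Lemma \ref{lem:cone} to $\Delta$ and $\pi x_j$. Let $S\subsetneq\C^k$ be an algebraic cone that contains the resulting cone and the branch locus of $\pi|_C$. Put
\[
C^\circ:=C\setminus\pi^{-1}(S).
\]
This is a $\C^*$-invariant manifold not containing $0$, and $\pi:C^\circ\to\C^k\setminus S$ is a locally biholomorphic covering. Let $\Sigma_j$ consist of $a_j$, $b_j$, and the exceptional scales from both applications of the lemma. Say $\Sigma_j$ has at most $N$ elements.

\begin{step*}[II]
There are $r_j,\mu_j>0$ and $R_j\ge L_j\to\infty$ with
\begin{equation}\label{eq:scales}
a_j\le r_j/L_j,\qquad R_jr_j=o(b_j),\qquad\mu_j\ge L_jr_j,
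\end{equation}
such that the following holds for $V_j:=V_{x_j,r_j}$, $\Delta_j:=(\Delta-\pi x_j)/r_j$, and $v_j(z):=u_j(x_j+r_jz)/\mu_j$. We have $\sup_{V_j\cap B(0,1)}v_j=1$ and
\begin{equation}\label{eq:growth}
v_j(z)\le(1+\tfrac1j)\max(1,|z|),\qquad v_j(z)\le R_j/L_j,\qquad z\in V_j\cap B(0,R_j).
\end{equation}
Moreover, uniformly for $z\in V_j$ and $w\in\Delta_j$ with norms in $[1/L_j,R_j]$,
\begin{equation}\label{eq:conical}
\dist(z/|z|,C)\to0,\qquad\dist(w/|w|,S)\to0 .
\end{equation}
\end{step*}

\begin{proof}
For $a_j\le r\le b_j$ let
\[
f_j(r):=\max\Big(1,\ \frac1r\sup_{V\cap B(x_j,r)}u_j\Big).
\]
Then $rf_j(r)$ is increasing, $f_j(b_j)=1$ by (a), and $L_j:=f_j(a_j)^{1/(5N)}\to\infty$ by (c). There are consecutive elements $s_j<t_j$ of $\Sigma_j\cap[a_j,b_j]$ with $f_j(s_j)\ge L_j^5f_j(t_j)$. In particular, $t_j\ge L_j^5s_j$. For $s_j':=L_j^2s_j$ and $t_j':=t_j/L_j^2$ we get
\[
f_j(s_j')\ge L_j^{-2}f_j(s_j)\ge L_j^3f_j(t_j)\ge L_jf_j(t_j').
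\]
Choose $r_j\in[s_j',t_j']$ such that $f_j(r_j)\ge f_j(s_j')$ and $f_j\le(1+\frac1j)f_j(r_j)$ on $[s_j',t_j']$. Put $\mu_j:=r_jf_j(r_j)$ and $R_j:=t_j'/r_j$. Then $R_j\ge f_j(r_j)/f_j(t_j')\ge L_j$, and \eqref{eq:scales} holds.

As $f_j(r_j)>1$, the number $\mu_j$ is the supremum of $u_j$ on $V\cap B(x_j,r_j)$. For $1\le R\le R_j$ we have $\sup_{V_j\cap B(0,R)}v_j\le Rf_j(Rr_j)/f_j(r_j)$, which gives \eqref{eq:growth}. Finally, $[r_j/L_j,R_jr_j]\subseteq[L_js_j,t_j/L_j]$. So every sequence taken from these intervals avoids $(\Sigma_j)$, and \eqref{eq:conical} follows from Lemma \ref{lem:cone}.
\end{proof}

Pass to a subsequence such that $V_j\to T$. Then $T\subseteq C$ by \eqref{eq:conical}. The set $T$ has enough real points, for otherwise (i) would hold with $h_j=r_j$. For $q\in C^\circ$ define
\[
\phi(q):=\lim_{\de\to0}\ \limsup_{j\to\infty}\ \sup_{V_j\cap B(q,\de)}v_j .
\]
Then $0\le\phi(q)\le\max(1,|q|)$, and $\phi=0$ outside $T$.

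\begin{step*}[III]
The function $\phi$ is plurisubharmonic on $C^\circ$.
\end{step*}

\begin{proof}
We describe $V_j$ along the complex line through a point $p\in C^\circ$; this description is used again in Steps (IV) and (V). Choose a small $\tau>0$, and then a small ball $U=B(\pi p,\varrho)\subseteq\C^k$ with $\ol U\cap S=\emptyset$. We can arrange that $C\cap\pi^{-1}(\ol U)\cap\ol{B(p,\tau)}=\ga(\ol U)$, where $\ga$ is a holomorphic section of $\pi$ near $\ol U$ with values in $B(p,\tau)$. Put $\Om:=\pi^{-1}(U)\cap B(p,\tau)$. Fix $c>1$ such that all points of $\ol\Om$ and $\ol U$ have norms in $(1/c,c)$, and let
\[
\Lambda_j:=\{\la\in\C:c/L_j<|\la|<R_j/c\}.
\]

By \eqref{eq:conical}, the set $\la^{-1}V_j\cap\ol\Om$ lies within distance $o(1)$ of $\ga(\ol U)$, and $\la^{-1}\Delta_j$ misses $\ol U$ for large $j$. Both statements are uniform in $\la\in\Lambda_j$. Hence, for large $j$, the map
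\[
\{(\la,\ze)\in\Lambda_j\times\Om:\la\ze\in V_j\}\to\Lambda_j\times U,\qquad(\la,\ze)\mapsto(\la,\pi\ze),
\]
is proper and locally biholomorphic. So it is a covering with at most $d$ sheets, possibly none. Since $U$ is simply connected, we obtain:
\begin{itemize}
\item[$(*)$] For $\la\in\Lambda_j$, the set $\la^{-1}V_j\cap\Om$ is the union of the images of at most $d$ holomorphic sections of $\pi$ over $U$. As $j\to\infty$, these sections converge to $\ga$ uniformly on $U$, and uniformly in $\la$.
\end{itemize}
The function
\[
\psi_j(\la,w):=\max\{v_j(\la\ze):\ze\in\la^{-1}V_j\cap\Om,\ \pi\ze=w\}
\]
is locally a finite maximum of plurisubharmonic functions, so it is plurisubharmonic on $\Lambda_j\times U$. By \eqref{eq:growth},
\begin{equation}\label{eq:psibound}
0\le\psi_j(\la,w)\le2\max(1,c|\la|),\qquad\psi_j(\la,w)\le R_j/L_j .
\end{equation}
By $(*)$, for $\la\in\C^*$ and $w\in U$,
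\begin{equation}\label{eq:phipsi}
\phi(\la\ga(w))=\lim_{\de\to0}\ \limsup_{j\to\infty}\ \sup_{B(w,\de)}\psi_j(\la,\cdot).
\end{equation}
By Hartogs' lemma, the right-hand side is the upper semicontinuous regularization of $\limsup_j\psi_j(\la,\cdot)$, which is plurisubharmonic. Taking $\la=1$ proves the claim.
\end{proof}

In the next two steps $p\in C^\circ$ is real. Then $\ga$ is real on $U\cap\R^k$, because $\pi$ is real and $C$ and $\Om$ are invariant under conjugation. Let $U':=B(\pi p,\varrho/2)$.

\begin{step*}[IV]
For large $j$, all real $\la\in\Lambda_j$, and all real $w\in U'$,
\[
\psi_j(\la,w)\le e_j(cr_j|\la|)/\mu_j .
\]
\end{step*}

\begin{proof}
Otherwise, along a subsequence, there are real $\la_j\in\Lambda_j$ and points $\ze_j\in\la_j^{-1}V_j\cap\Om$ with $w_j:=\pi\ze_j\in U'\cap\R^k$, such that $z_j:=x_j+r_j\la_j\ze_j$ satisfies $u_j(z_j)>e_j(|z_j-x_j|)$. We have $|z_j-x_j|\le R_jr_j=o(b_j)$. By (b), $z_j$ is not real, so $\ve_j:=|\Im\ze_j|>0$.

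We may assume $w_j\to w\in U\cap\R^k$. By $(*)$, $\ze_j$ tends to the real point $\ga(w)\in\Om$, and so $\ve_j\to0$. We may also assume $\Im\ze_j/\ve_j\to\nu$, a real unit vector in $\ker\pi$, and that the sign of $\la_j$ is constant. Up to this sign, $V_{\Re z_j,|\Im z_j|}$ equals
\[
W_j:=(\la_j^{-1}V_j-\Re\ze_j)/\ve_j .
\]
In a given bounded set, and for large $j$, only the sections $\ga_j$ from $(*)$ contribute to $W_j$. The point that $\ga_j$ contributes over $w'\in\C^k$ is
\[
\frac{\ga_j(w_j+\ve_jw')-\Re\ze_j}{\ve_j}=\frac{\ga_j(w_j)-\Re\ze_j}{\ve_j}+\ga'(w)w'+o(1),
\]
locally uniformly in $w'$, by the Cauchy estimates. Along a subsequence, for each section the first term on the right converges or tends to infinity. Thus $W_j$ converges to a union $W$ of at most $d$ translates of the space $E:=\ga'(w)\C^k$, and $i\nu\in W$.

The space $E$ is invariant under conjugation and meets $\ker\pi$ only at $0$. Hence $\nu\notin E$, and $i\nu+E$ has no real point. The other translates form an algebraic set that contains $W\cap\R^n$ but not $i\nu$. So $W$ is deficient and (ii) holds, contrary to our assumption.
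\end{proof}

\begin{step*}[V]
We have $\phi(\la p)=0$ for all $p\in C^\circ\cap\R^n$ and $\la\in\C^*$.
\end{step*}

\begin{proof}
Fix a non-real $\la$. For real $w\in U'$ apply Lemma \ref{lem:annulus} to $\psi_j(\cdot,w)$ with $\al=2c/L_j$ and $\be=R_j/(2c)$. By \eqref{eq:psibound} and Step (IV), for large $j$ we may take $M_0=2$, $M_1=R_j/L_j$, and $g(t)=e_j(cr_jt)/\mu_j$. By \eqref{eq:scales} and (b),
\[
\int_\al^\be\frac{g(t)}{t^2}\,dt\le\frac{cr_j}{\mu_j}\int_{a_j}^\infty\frac{e_j(t)}{t^2}\,dt\le\frac c{L_j}.
\]
Therefore
\[
\psi_j(\la,w)\le\eta_j:=\frac c{L_j}\Big(\frac8{|\la|}+4|\la|+\frac{|\la|^2}{|\Im\la|}\Big),\qquad w\in U'\cap\R^k,
\]
and $\eta_j\to0$.

Now let $w\in B(\pi p,\varrho/4)$ be non-real. Apply Lemma \ref{lem:annulus} to the function $\ze\mapsto\psi_j(\la,\Re w+\ze\Im w/|\Im w|)-\eta_j$ at $\ze=i|\Im w|$, with $g=0$, $\be=\varrho/4$, and $\al\to0$. This gives
\[
\psi_j(\la,w)\le\eta_j+16\max(1,c|\la|)\,|\Im w|/\varrho .
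\]
So $\phi(\la p)=0$ by \eqref{eq:phipsi}. The nonnegative subharmonic function $\la\mapsto\phi(\la p)$ thus vanishes off the real axis, hence on all of $\C^*$.
\end{proof}

\begin{step*}[VI]
We have $\phi<1$ on $C^\circ$.
\end{step*}

\begin{proof}
Let $Y$ be a connected component of $C^\circ$. It is the intersection of $C^\circ$ with an irreducible component of $C$. So $Y$ is $\C^*$-invariant and $C\setminus Y$ is algebraic.

If $Y$ has no real point, then $T\cap\R^n\subseteq C\setminus Y$. Since $T$ has enough real points, $T\subseteq C\setminus Y$, and so $\phi=0$ on $Y$. If $Y$ has a real point $p$, then $Y\cap\R^n$ contains $\ga(U\cap\R^k)$, which is not pluripolar in $Y$. In this case Step (V) and Lemma \ref{lem:liouville} give the claim.
\end{proof}

\begin{step*}[VII]
There is $q\in C^\circ$ with $\phi(q)\ge1$.
\end{step*}

\begin{proof}
By Step (II), along a subsequence there are $z_j\in V_j\cap B(0,1)$ with $v_j(z_j)\to1$ and $\pi z_j\to w$. Take $a\in\C^k\setminus S$. As $S$ is an algebraic cone, the line $w+\C a$ meets it in a finite set. After rescaling $a$, the circle $\{w+e^{i\vartheta}a\}$ misses $S$. Let $G$ be a ball containing this circle, and choose $R>1$ with $C\cap\pi^{-1}(\ol G)\subseteq B(0,R)$.

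Since $V_j\to T\subseteq C$, the map $\pi:V_j\cap\pi^{-1}(G)\cap B(0,R)\to G$ is proper for large $j$. By Lemma \ref{lem:push} and the maximum principle, there are $q_j\in V_j\cap B(0,R)$ with $\pi q_j=\pi z_j+e^{i\vartheta_j}a$ and $v_j(q_j)\ge v_j(z_j)$. Any cluster point $q$ of $(q_j)$ lies in $C^\circ$ and satisfies $\phi(q)\ge1$.
\end{proof}

Steps (VI) and (VII) contradict each other. Theorem \ref{thm:core} is proved. \qed

\section{Characterization by limit varieties}\label{sec:char}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $V$ be a variety of any dimension and codimension.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For $\xi\in V\cap\R^n$, the condition $\PLloc(\xi)$ holds if and only if every $T\in\cL_\xi(V)$ has enough real points.
\end{enumerate}
Let $V$ be algebraic and let $\om$ be a gauge.
\begin{enumerate}[label=\textup{(\arabic*)},start=2]
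\item $\SPL$ holds if and only if every $T\in\cL(V)$ has enough real points.
\item $\PL(\om)$ holds if and only if every $T\in\cL_{(\om)}(V)$ has enough real points.
\item For unbounded $\om$, the condition $\PL\{\om\}$ holds if and only if every $T\in\cL_{\{\om\}}(V)$ has enough real points.
\end{enumerate}
\end{theorem}

\subsection{Auxiliary results}

For the necessity we construct test functions. Gluing them to $|\Im z|$ by means of the pluriharmonic function $|\Im z|^2-|\Re z|^2$ is a standard device in this subject; cf.\ \cite{Hor,MTV98,BMT04}.

\begin{lemma}\label{lem:test}
Let $T$ be deficient and $A>0$. There are $R,\rho\ge1$ and an open neighborhood $\cN$ of $T$ with the following property. If $V_{x,r}\in\cN$, then there is a continuous plurisubharmonic function $u$ on $\C^n$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u(z)\le|\Im z|+Rr$ everywhere, and $u(z)=|\Im z|$ outside $B(x,Rr)$;
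\item $u(z)\le\rho|\Im z|$ on $V$;
\item $u(z)>A|\Im z|+r$ for some $z\in V\cap B(x,Rr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a polynomial $f$ that vanishes on $T\cap\R^n$ and a point $p\in T$ with $f(p)\ne0$. Choose $R>\max(1,|p|)$ such that $R/8-|p|^2/(2R)>A|\Im p|+1$. Normalize $f$ so that $|f|\le1$ on $B(0,R)$. Choose $\eta>0$ so small that $\chi:=\max(0,1+\eta\log|f|)$ satisfies $\chi(p)\ge1/2$. For $|z|\le R$,
\[
H(z):=\frac R4\chi(z)+\frac{|\Im z|^2-|\Re z|^2}{2R}\le|\Im z|+\frac R4\chi(z)-\frac{|z|^2}{2R}.
\]
In particular, $H<|\Im z|$ near the sphere $|z|=R$. So the function $\Phi$ that equals $\max(|\Im z|,H)$ on $B(0,R)$ and $|\Im z|$ elsewhere is continuous and plurisubharmonic. It satisfies $\Phi\le|\Im z|+R$ and $\Phi(p)>A|\Im p|+1$.

We have $\Phi=|\Im z|$ outside the compact set $X:=\{|z|\le R,\ |f|\ge e^{-1/\eta}\}$, and $X$ misses $T\cap\R^n$. Hence $T$ misses $X\cap\{|\Im z|\le\ve\}$ for some $\ve>0$. Let $\cN$ consist of the closed sets that miss this compact set and meet the open set $\{|z|<R,\ \Phi>A|\Im z|+1\}$. Then $\rho:=1+R/\ve$ and $u(z):=r\Phi((z-x)/r)$ have the required properties.
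\end{proof}

\subsection{Proof of Theorem \ref{thm:main}($\Leftarrow$)}

In each case we assume that the condition fails, and we use Theorem \ref{thm:core} to find a deficient member of the corresponding family.

\smallskip
(1) Fix a small $r_1$. There are $u_j\in\PSH(V\cap B(\xi,r_1))$, with $u_j\le1$ and $u_j\le0$ at the real points, and $\ze_j\in V\cap B(\xi,1/j)$ with $u_j(\ze_j)>j|\Im\ze_j|$. Then $0<|\Im\ze_j|<1/j$. Apply Theorem \ref{thm:core} to the functions $b_ju_j$, with
\[
x_j=\Re\ze_j,\qquad a_j=2|\Im\ze_j|,\qquad b_j=j^{-1/2},\qquad e_j=0 .
\]
The quotient in (c) is at least $\sqrt j/2$. In both alternatives $y_j\to\xi$ and $h_j\to0$, so the deficient limit belongs to $\cL_\xi(V)$.

\smallskip
(2) There are $u_j$ satisfying the hypotheses in $\SPL$ and $\ze_j\in V$ with $u_j(\ze_j)>j|\Im\ze_j|$. Take $x_j,a_j,e_j$ as in (1), and $b_j>a_j$ so large that $u_j\le2b_j$ on $V\cap B(x_j,b_j)$. Theorem \ref{thm:core}, applied to $u_j/2$, gives a deficient member of $\cL(V)$.

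\smallskip
(3) For $A=j$ there is $\rho_j$ for which no constant $M$ works. Choose $N_j\ge j$ such that
\[
jK\rho_j\Big(\frac1{N_j}+\int_{N_j}^\infty\frac{\om(t)}{t^2}\,dt\Big)\le1 .
\]
There are $u_j\in\PSH(V)$, with $u_j\le|\Im z|+O(\om(z))$ and $u_j\le\rho_j|\Im z|$, and $\ze_j\in V$ such that $u_j(\ze_j)>j|\Im\ze_j|+jN_j\om(\ze_j)$. Put
\[
x_j:=\Re\ze_j,\qquad a_j:=|\Im\ze_j|+N_j\om(x_j),\qquad e_j(t):=j\rho_j\om(|x_j|+t).
\]
Then $\ze_j\in B(x_j,a_j)$ and $u_j(\ze_j)>ja_j$. Since $a_j\ge N_j\om(x_j)\ge N_j$,
\[
\int_{a_j}^\infty\frac{e_j(t)}{t^2}\,dt\le jK\rho_j\Big(\frac{\om(x_j)}{a_j}+\int_{a_j}^\infty\frac{\om(t)}{t^2}\,dt\Big)\le1 .
\]
As $\om(t)=o(t)$, we can choose $b_j$ as in (2) and apply Theorem \ref{thm:core} to $u_j/2$. In case (i), $h_j\ge a_j\ge j\om(y_j)$. In case (ii),
\[
\rho_jh_j\ge u_j(z_j)>e_j(|z_j-x_j|)\ge j\rho_j\om(y_j).
\]
So the deficient limit belongs to $\cL_{(\om)}(V)$.

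\smallskip
(4) For $\ka=1$ and $A=j+1$ there are $\rho_j\ge1$ and $\eta_j\in(0,1]$ for which no pair $(\de,M)$ works. Put $\de_j:=\eta_j/(2jK)$. By compactness, the distance from $V_{y,\om(y)}$ to $\cT_\om(V)$ tends to $0$ as $|y|\to\infty$. Moreover, $(T,s)\mapsto T/s$ is uniformly continuous for $s\in[\de_j/\rho_j,1]$. We can therefore choose $M_j$ so large that:
\begin{itemize}
\item $\om(t)\ge M_j$ implies $4\om(t)\le t$;
\item for each $y\in\R^n$ with $\om(y)\ge M_j/K$ there is $T\in\cT_\om(V)$ with
\begin{equation}\label{eq:close}
d_H(V_{y,s\om(y)},T/s)\le1/j,\qquad\de_j/\rho_j\le s\le1 .
\end{equation}
\end{itemize}
There are $u_j\in\PSH(V)$, with $u_j\le|\Im z|+\om(z)$ and $u_j\le\rho_j|\Im z|+\de_j\om(z)$, and $\ze_j\in V$ such that
\[
u_j(\ze_j)>(j+1)|\Im\ze_j|+\eta_j\om(\ze_j)+M_j .
\]
In particular, $j|\Im\ze_j|+M_j<\om(\ze_j)$. For $j\ge3$ put
\[
x_j:=\Re\ze_j,\qquad b_j:=\om(\ze_j),\qquad a_j:=|\Im\ze_j|+\eta_jb_j/j<b_j,\qquad e_j:\equiv a_j .
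\]
Then $\ze_j\in B(x_j,a_j)$ and $u_j(\ze_j)>ja_j$. The ball $B(x_j,b_j)$ lies in $B(\ze_j,|\ze_j|/2)$, so $b_j/K\le\om\le Kb_j$ on it. Hence, on $V\cap B(x_j,b_j)$,
\[
u_j\le(K+1)b_j,\qquad u_j\le\rho_j|\Im z|+a_j/2 .
\]

Apply Theorem \ref{thm:core} to $u_j/(K+1)$. In both alternatives we have $y_j\in B(x_j,b_j)$, $h_j=o(b_j)$, and
\[
h_j\ge\frac{a_j}{2\rho_j}\ge\frac{\de_jKb_j}{\rho_j}\ge\frac{\de_j}{\rho_j}\,\om(y_j).
\]
So $s_j:=h_j/\om(y_j)$ tends to $0$, and \eqref{eq:close} applies to $y_j$ and $s_j$. It yields $T_j\in\cT_\om(V)$ such that $T_j/s_j$ has the same deficient limit as $V_{y_j,h_j}$. \qed

\subsection{Proof of Theorem \ref{thm:main}($\Rightarrow$)}

Assume that the condition holds with the constant $A$, and that the corresponding family contains a deficient set $T$. In cases (1)--(3), write $T=\lim V_{x_j,h_j}$ as in the definition of the family. For large $j$, let $u_j$ be the function that Lemma \ref{lem:test} gives for $(x,r)=(x_j,h_j)$.

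\smallskip
(1) Here we use the lemma with $2r_1A$ in place of $A$. For large $j$, the function $u_j/(2r_1)$ satisfies the hypotheses in $\PLloc(\xi)$, and $B(x_j,Rh_j)\subseteq B(\xi,r_2)$. This contradicts (c).

\smallskip
(2) The function $u_j$ satisfies the hypotheses in $\SPL$, and (c) contradicts the conclusion.

\smallskip
(3) The functions $u_j$ satisfy the hypotheses in $\PL(\om)$ with one and the same $\rho$. Note that $h_j\to\infty$. By (c),
\[
h_j<M\om(|x_j|+Rh_j)\le MK\big(\om(x_j)+\om(Rh_j)\big)=o(h_j),
\]
which is impossible.

\smallskip
(4) Let $R,\rho,\cN$ be as in Lemma \ref{lem:test}. Choose $T'\in\cT_\om(V)$ and $0<s\le\ka/(KR)$ with $T'/s\in\cN$. There are $x_j$ with $|x_j|\to\infty$ and $V_{x_j,h_j}\in\cN$, where $h_j:=s\om(x_j)\to\infty$. For large $j$ we have $\om(x_j)/K\le\om\le K\om(x_j)$ on $B(x_j,Rh_j)$. So the functions $u_j$ from the lemma satisfy the hypotheses in $\PL\{\om\}$ for every $\de>0$. With $\eta=s/(2K)$, the conclusion and (c) give $h_j<h_j/2+M$, which is impossible. \qed

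\begin{remark}
The necessity used only restrictions to $V$ of continuous plurisubharmonic functions on $\C^n$ that agree with a multiple of $|\Im z|$ outside a compact set. Hence none of the four conditions changes if $\PSH(V)$ is replaced by a subclass containing these functions.
\end{remark}

\section{Differential operators}\label{sec:pde}

Let $P$ be a polynomial of degree $m\ge1$ in $n\ge2$ variables. Let $\cS$ be the unit sphere in the space of complex polynomials of degree at most $m$, for the Euclidean norm of the coefficients. For $Q\neq0$, $x\in\R^n$, and $r>0$ put
\[
Q_{x,r}:=\frac{Q(x+r\,\cdot)}{\|Q(x+r\,\cdot)\|}.
\]
Polynomials of real type were defined in the introduction; nonzero constants are of real type.

\begin{theorem}\label{thm:pde}
Let $\om$ be a weight function.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $P(D)$ is surjective on $\cA(\R^n)$ if and only if every limit of $(P_m)_{x_j,r_j}$ with $|x_j|=1$ and $r_j\to0$ is of real type.
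\item $P(D)$ has a right inverse on $C^\infty(\R^n)$, or equivalently on $\cD'(\R^n)$, if and only if every limit of $P_{x_j,r_j}$ with $r_j\to\infty$ is of real type.
\item $P(D)$ has a right inverse on $\cE^{(\om)}(\R^n)$ if and only if every limit of $P_{x_j,r_j}$ with $r_j/\om(x_j)\to\infty$ is of real type.
\item $P(D)$ is surjective on $\cE^{\{\om\}}(\R^n)$ if and only if every limit of $(Q_j)_{0,s_j}$ is of real type, where $s_j\to0$ and each $Q_j$ is a cluster point of $P_{x,\om(x)}$ as $|x|\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exponent}
There is a rational number $\be(P)\in[0,1]$ such that, for every gauge $\om$,
\[
V(P)\text{ satisfies }\PL(\om)\quad\Longleftrightarrow\quad t^{\be(P)}=O(\om(t))\ \text{ as }t\to\infty .
\]
Thus, for a weight function $\om$, the right-hand side characterizes the existence of a right inverse on $\cE^{(\om)}(\R^n)$. A right inverse on $C^\infty(\R^n)$ exists if and only if $\be(P)=0$, that is, if and only if one exists on every Gevrey class of Beurling type. For fixed $m$ and $n$, only finitely many values $\be(P)$ occur.
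\end{theorem}

\subsection{Auxiliary results}

\begin{lemma}\label{lem:poly}
The map $Q\mapsto V(Q)$ is continuous on $\cS$. The set $V(Q)$ has enough real points if and only if $Q$ is of real type. The set $\cB\subseteq\cS$ of polynomials that are not of real type is semialgebraic.
\end{lemma}

\begin{proof}
Continuity follows from Hurwitz' theorem on complex lines.

An algebraic set has enough real points if and only if each of its irreducible components does. So let $Q$ be irreducible. If its real zeros are Zariski dense in $V(Q)$, then $Q$ divides its conjugate, and we may assume that $Q$ is real. Moreover, $\nabla Q\neq0$ at some real zero, so $Q$ changes sign. Conversely, the real zeros of a real polynomial that changes sign form a set of dimension $n-1$. Such a set lies in no proper algebraic subset of $V(Q)$.

Since all factors have degree at most $m$, membership in $\cB$ is expressed by a first-order formula over $\R$ in the real and imaginary parts of the coefficients. The last claim follows from the Tarski--Seidenberg theorem; see \cite{BCR}.
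\end{proof}

As $\cS$ is compact, the limit varieties of $V(P)$ in each of our families are exactly the zero sets of the corresponding limits of polynomials.

\subsection{Proof of Theorem \ref{thm:exponent}}

For $Q\in\cB$, $\de>0$, and $t\ge1$, let $g_{Q,\de}(t)$ be the supremum of the set
\[
\{1\}\cup\{r\in(0,t]:\|P_{x,r}-Q\|<\de\text{ for some }x\in\R^n\text{ with }|x|\le t\}.
\]
Then $1\le g_{Q,\de}(t)\le t$. By the Tarski--Seidenberg theorem, $g_{Q,\de}$ is semialgebraic, and its graph lies in an algebraic curve whose degree is bounded in terms of $m$ and $n$. The Puiseux expansion at infinity gives $g_{Q,\de}(t)\sim c\,t^{\be(Q,\de)}$ with $c>0$. Here $\be(Q,\de)\in[0,1]$ is rational, with denominator bounded in terms of $m$ and $n$. So we may define
\[
\be(P):=\max_{Q\in\cB}\ \min_{\de>0}\ \be(Q,\de).
\]

We claim that $Q$ is a limit of $P_{x_j,r_j}$ with $r_j/\om(x_j)\to\infty$ if and only if $g_{Q,\de}/\om$ is unbounded for every $\de>0$. Given such a sequence, put $t_j:=\max(|x_j|,r_j)$. Then $g_{Q,\de}(t_j)\ge r_j$ for large $j$, while $\om(t_j)=o(r_j)$. Conversely, if $g_{Q,1/j}(t_j)>j\om(t_j)$, then there are $x_j,r_j$ with $\|P_{x_j,r_j}-Q\|<1/j$ and $r_j>j\om(t_j)\ge j\om(x_j)$. This proves the claim.

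By Theorem \ref{thm:main}(3) and Lemma \ref{lem:poly}, $\PL(\om)$ therefore holds if and only if for each $Q\in\cB$ there is $\de$ with $t^{\be(Q,\de)}=O(\om(t))$. This means that $t^{\be(P)}=O(\om(t))$. The statements on right inverses follow from Theorem \ref{thm:known}. \qed

\subsection{Proof of Theorem \ref{thm:pde}}

Combine Theorem \ref{thm:known}, Theorem \ref{thm:main}, and Lemma \ref{lem:poly}. This gives (3) and (4) at once.

For (1), note that $(P_m)_{x,r}=(P_m)_{x/|x|,r/|x|}$ for $x\neq0$. Note also that all limits are constant if $r_j\to0$ and $x_j\to\xi$ with $P_m(\xi)\ne0$.

For (2), Theorem \ref{thm:exponent} shows that $\PL(\log(e+t))$ is equivalent to $\PL(\om)$ for the gauge $\om\equiv1$. Now apply Theorem \ref{thm:main}(3) to this gauge. \qed

\subsection{Decidability}

\begin{corollary}\label{cor:decide}
Fix $m$, $n$, and $\om(t)=1+t^{1/s}$ with rational $s>1$. Each of the four properties in Theorem \ref{thm:pde} defines a semialgebraic set of polynomials of degree $m$, and defining inequalities for it can be computed by an algorithm.

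For fixed $P$, the set of real $s>1$ for which $P(D)$ is surjective on the Roumieu--Gevrey class of order $s$ is a finite union of points and intervals.
\end{corollary}

\begin{proof}
The criteria are first-order formulas over the ordered field $\R$. For instance, the one in (2) reads
\[
\forall Q\in\cB\ \ \exists\de>0\ \ \forall x\in\R^n\ \ \forall r>1/\de:\quad\|P_{x,r}-Q\|\ge\de .
\]
Effective quantifier elimination gives the first assertion. If $s$ is a variable, the criterion in (4) is a formula over the real exponential field. By Wilkie's theorem \cite{Wilkie}, every subset of $\R$ defined by such a formula is a finite union of points and intervals.
\end{proof}

The last set need not be an interval. Braun \cite{Braun} found an operator on $\R^3$ for which it is $(1,2)\cup[6,\infty)$.

\section{Comparison and conclusions}\label{sec:comparison}

\subsection{The results for surfaces}

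The local results in \cite{BMT04,Hei,BMT11} use the limit varieties $T_{\ga,d}V=\lim_{t\to0}V_{\ga(t),t^d}$, where $d\ge1$ and $\ga$ is a real Puiseux curve with $|\ga(t)-\xi|\sim t$. Heinrich \cite{Hei} proved that $\PLloc(\xi)$ implies $\SPL$ for all of them. By \cite{BMT11}, for surfaces in $\C^3$ this property together with near hyperbolicity is also sufficient.

For a hypersurface germ in any dimension, limits along sequences give nothing more than limits along curves. Indeed, by \eqref{eq:taylor} and Hurwitz' theorem, each $T\in\cL_\xi(V)$ is the zero set of a polynomial. So the set of $(x,r,\de)$ with $|x-\xi|+r+d_H(V_{x,r},T)<\de$ is subanalytic. By the curve selection lemma, $T$ is a limit along a real analytic arc. Up to a real translation and a dilation, it is then one of the $T_{\ga,d}V$.

A variety with $\SPL$ has enough real points, by Theorem \ref{thm:main}(2). Theorem \ref{thm:main}(1) therefore shows that Heinrich's condition alone is sufficient for hypersurfaces of every dimension, and that $\SPL$ may be weakened in it to a purely algebraic requirement. For global conditions on surfaces, the redundancy of hyperbolicity assumptions was found in \cite{BMT06b}; Step (IV) plays the corresponding role here. Optimal Gevrey classes for right inverses, the subject of Theorem \ref{thm:exponent}, were studied for $n=3$ in \cite{BMT04b}.

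All our results on operators concern the whole space $\R^n$. On other convex domains the Phragm\'en--Lindel\"of conditions involve support functions with sharp constants, which our compactness argument does not control.

\subsection{Examples}

The classical counterexamples can be read off from Theorem \ref{thm:pde}. For $P=z_1^2+z_2^2$ in three variables and $x=(0,0,1)$, every $P_{x,r}$ is a multiple of $P$, which is not of real type. So $P(D)$ is not surjective on $\cA(\R^3)$; cf.\ \cite{Pic}. For the Schr\"odinger symbol $z_1^2-z_2$, the centers $x=(0,-r^2)$ with $r\to\infty$ give a multiple of $z_1^2+1$ in the limit. So there is no right inverse on $C^\infty(\R^2)$.

We end with a family of operators in any number of variables.

\begin{corollary}
Let $P=\sum_{i=1}^nc_iz_i^{m_i}$ with real $c_i\ne0$ and
\[
m=m_1=\dots=m_q>m_{q+1}\ge\dots\ge m_n\ge1,\qquad m,q\ge2 .
\]
Then $P(D)$ has a right inverse on $C^\infty(\R^n)$ if and only if $P_m$ changes sign and, in addition, $q\ge3$ or $m=2$.
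\end{corollary}

\begin{proof}
A diagonal form in at least three variables defines a smooth projective hypersurface of positive dimension, so it is irreducible. For $q=2$, all linear factors of $P_m$ are real up to constants if and only if $m=2$ and $c_1c_2<0$. Hence the stated condition says that $P_m$ is of real type. It is necessary, since $P_{0,r}$ tends to a multiple of $P_m$ as $r\to\infty$.

Conversely, let $P_{x_j,r_j}\to Q$ with $r_j\to\infty$. We may assume that each ratio $|x_{j,i}|/r_j$ converges in $[0,\infty]$. The nonconstant part of $(x_{j,i}+r_jz_i)^{m_i}$ has norm comparable to $r_j\max(r_j,|x_{j,i}|)^{m_i-1}$, and it is asymptotically linear if the ratio tends to $\infty$. So $Q$ is a real affine function if $\|P(x_j+r_j\,\cdot)\|/r_j^m$ is unbounded.

Otherwise the ratios with $i\le q$ are bounded, and $Q$ is a multiple of $P_m(z+b)+\ell$. Here $b\in\R^n$ and $\ell$ is a real affine function of $z_{q+1},\dots,z_n$. If $\ell=0$, this is of real type by assumption. If $\ell$ is nonconstant, it is irreducible and changes sign. If $\ell$ is a nonzero constant, it changes sign because $P_m$ does. It is also irreducible, because the homogenization of $P_m+\ell$ is a diagonal form in $q+1\ge3$ variables. Theorem \ref{thm:pde}(2) completes the proof.
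\end{proof}

\end{document}
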